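\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Hp}{\mathbb{H}_+}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}

\title{\large\textbf{STABILITY OF THE GAP AND UNIQUENESS OF EQUILIBRIUM STATES FOR QUANTUM LEE-YANG MAGNETS}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a class of quantum Heisenberg models on $\mathbb{Z}^d$ obeying the Lee-Yang theorem, which includes the antiferromagnet in a staggered field, we prove that the spectral gap opened by an arbitrarily weak field survives every sufficiently small finite-range perturbation. The perturbed system has exactly one ground state, and exactly one KMS state at each temperature. We also obtain exponential decay of boundary effects and analyticity in the perturbation, uniformly down to zero temperature.
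\end{abstract}

\section{Introduction}

The theorem of Lee and Yang \cite{LY} is often summarized by saying that a ferromagnet in a non-zero field has no phase transition. More than fifty years ago, Asano \cite{As} and Suzuki and Fisher \cite{SF} extended it to quantum spins, and it has recently been found to imply a gap above the ground state \cite{RT,BGLW}. Two basic questions about these quantum systems have, to our knowledge, remained open. Does the gap persist when a weak interaction of general form is added throughout the lattice? Is the equilibrium state of the infinite system unique? The obstacle is the same in both cases: neither a general perturbation nor a general boundary condition respects the Lee-Yang property.

In this note, we answer both questions for the following models. Fix $d\geq1$ and a spin $s\in\{\frac12,1,\dots\}$. Each site $x\in\mathbb{Z}^d$ carries the operators $\sigma^i_x=S^i_x/s$, $i=1,2,3$, on $\mathbb{C}^{2s+1}$. For finite $\Lambda\subset\mathbb{Z}^d$, let $\cA_\Lambda$ be the algebra of operators on $\cH_\Lambda=(\mathbb{C}^{2s+1})^{\otimes\Lambda}$, and set
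\begin{equation}\label{H0}
H^0_\Lambda=-\sum_{\{x,y\}\subset\Lambda}\sum_{i=1}^3J^i_{xy}\sigma^i_x\sigma^i_y-\sum_{x\in\Lambda}\big(h^1_x\sigma^1_x+h^3_x\sigma^3_x\big).
\end{equation}
The coefficients are real, $J^i_{xy}=0$ for $|x-y|_\infty>R$, and
\begin{equation}\label{conds}
\max\big(|J^2_{xy}|,|J^3_{xy}|\big)\leq J^1_{xy}\leq J,\qquad h\leq h^1_x\leq J,\qquad |h^3_x|\leq J,
\end{equation}
where $R\geq1$ and $J\geq h>0$ are arbitrary. Examples are the Heisenberg and XY ferromagnets in a field, and the Ising model in a longitudinal and a transverse field. So is the Heisenberg antiferromagnet in a staggered field, for which a rotation of one sublattice gives $(J^1,J^2,J^3)=(1,1,-1)$.

A \emph{perturbation} is a family of operators $\Phi(X)\in\cA_X$, indexed by the non-empty sets $X$ of diameter at most $R$. We write
\[
H^\Phi_\Lambda=H^0_\Lambda+\sum_{X\subset\Lambda}\Phi(X),\qquad \norm{\Phi}=\sup_X\norm{\Phi(X)}.
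\]
No symmetry, sign condition or translation invariance is required of $\Phi$. Our main result reads as follows.

\begin{theorem}\label{main}
There are $\varepsilon_0,\gamma>0$, depending only on $d,s,R,J,h$, such that the following holds for every self-adjoint $\Phi$ with $\norm\Phi\leq\varepsilon_0$.
\begin{itemize}
\item[(a)] For every finite $\Lambda$, the lowest eigenvalue of $H^\Phi_\Lambda$ is simple and lies at least $\gamma$ below the rest of the spectrum.
\item[(b)] The infinite system has exactly one ground state. In its GNS representation, $0$ is a simple eigenvalue of the Hamiltonian, and there is no spectrum in $(0,\gamma)$.
\item[(c)] The infinite system has exactly one KMS state at each $\beta\in(0,\infty)$.
\end{itemize}
\end{theorem}

The proof also gives estimates that are uniform at low temperature. Write $\langle O\rangle_{\beta,H}=\tr(Oe^{-\beta H})/\tr e^{-\beta H}$.

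\begin{theorem}\label{quant}
Let $\beta_0>0$. There are $\varepsilon_0,c,C>0$, depending only on $d,s,R,J,h,\beta_0$, such that the following holds for $\beta\geq\beta_0$, $\norm\Phi\leq\varepsilon_0$, finite $\Lambda$, $\emptyset\neq X\subset\Lambda$ and $O\in\cA_X$.
\begin{itemize}
\item[(a)] If $\Phi$ is self-adjoint, $Y\subset\Lambda$, and $V\in\cA_Y$ is self-adjoint, of any norm, then
\[
\big|\langle O\rangle_{\beta,H^\Phi_\Lambda+V}-\langle O\rangle_{\beta,H^\Phi_\Lambda}\big|\leq\norm O\,e^{C|X|-c\dist(X,Y)}.
\]
\item[(b)] Even if $\Phi$ is not self-adjoint, $\tr e^{-\beta H^\Phi_\Lambda}\neq0$ and $|\langle O\rangle_{\beta,H^\Phi_\Lambda}|\leq\norm O\,e^{C|X|}$.
\end{itemize}
\end{theorem}

We start from the key idea of Fr\"ohlich and Rodriguez \cite{FR1}, which has its roots in work of Penrose and Lebowitz \cite{PL}: a Lee-Yang theorem for \emph{modified} partition functions carries the output of a large-field cluster expansion to the whole half-plane $\Hp=\{\operatorname{Re}u>0\}$ of fields. Here the modifications consist in pinning variables of a space-time representation of the \emph{unperturbed} model. An arbitrary state of the perturbed model defines a complex-valued function of such pinnings, which satisfies local equations and grows at most exponentially. Our main technical result, Proposition \ref{PL}, is a Phragm\'en-Lindel\"of principle for these functions.

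Section \ref{survey} reviews earlier work and provides the form of the Lee-Yang theorem that we need. Proposition \ref{PL} is proven in Section \ref{pinned}. In Section \ref{apps}, we deduce Theorems \ref{main} and \ref{quant}, as well as clustering and analyticity of correlations.

\section{Gaps and uniqueness - a brief survey}\label{survey}

\subsection*{Classical spins}

For the Ising ferromagnet, uniqueness of the Gibbs state in a field is due to Ruelle \cite{Ru} and to Lebowitz and Martin-L\"of \cite{LM}, who combine the Lee-Yang theorem with correlation inequalities. Exponential clustering was derived from the absence of zeros in \cite{PL,FR2}. In \cite{FR1}, correlations are shown to be analytic in the field and to have the same limit for all boundary conditions \emph{under which the Lee-Yang theorem holds}. The general theory of Dobrushin and Shlosman \cite{DS} gives stability under perturbations, but assumes estimates valid for all boundary conditions.

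\subsection*{Quantum spins in a field}

KMS states are unique at high temperature for any bounded finite-range interaction \cite[Proposition 6.2.45]{BR}. For Heisenberg models in a field, transverse correlations decay exponentially at all temperatures \cite{BU}. Following work of Wong, Bravyi, Gosset and Liu \cite{WBGL}, a gap proportional to the field was established for spin $\frac12$ by Rayudu and Takahashi \cite{RT} and, with the optimal constant, by Bravyi, Gosset, Liu and Wong \cite{BGLW}. Wei \cite{Wei} extended this to non-self-adjoint generators and higher spins.

These are the results closest to ours. They concern finite systems that have the Lee-Yang property exactly, and this is a rigid requirement: for instance, a qubit Hamiltonian whose Gibbs operator has the property at all temperatures contains no three-spin interaction \cite{Wei}. For $\Phi=0$, the bound of \cite{BGLW} is much better than our $\gamma$. It holds on any graph, and it allows fields in the $2$-direction and couplings $\sigma^2_x\sigma^3_y$, which we can include only as part of $\Phi$. Some restriction on the graph is necessary for Theorem \ref{main}, since the Ising model on a regular tree has several Gibbs states in a weak field at low temperature.

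\subsection*{Stability of gapped ground states}

Whether a gapped interaction has a neighborhood of gapped interactions is a central question about quantum phases \cite[Section 4]{Na}. A gap alone does not suffice \cite{MZ}. Stability is known for non-interacting spins \cite{Ya}, for commuting and frustration-free models under additional local conditions \cite{BHM,MZ,NSY}, and for free fermions \cite{DRS}. Such methods apply to \eqref{H0} in a strong field, and in special cases like the isotropic ferromagnet, whose ground state is a product. They do not apply to the antiferromagnet or the XY model in a weak field.

\subsection*{A Lee-Yang theorem with insertions}

Let $|p\rangle$, $p=0,\dots,2s$, be the standard eigenbasis of $\sigma^3$, in which $\sigma^\pm=(\sigma^1\pm i\sigma^2)/2$ have non-negative entries. The next statement is a variant of the theorem of \cite{As,SF}, proven by Asano's method. That projections onto states transverse to the field preserve the Lee-Yang property is also exploited in \cite{WBGL}.

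\begin{proposition}\label{LYprop}
Consider a finite product of operators on $\cH_\Lambda$ of the following types:
\begin{itemize}
\item[(i)] $\exp\big(t[u\sum_x(\sigma^1_x-1)+K]\big)$, where $t\geq0$ and, up to a constant, $-K$ has the form \eqref{H0} with $J^1_{xy}\geq|J^2_{xy}|,|J^3_{xy}|$ and $h^1_x\geq0$;
\item[(ii)] $t+\sigma^\pm_x$ or $t+(1\pm\sigma^3_x)/2$, where $t>0$;
\item[(iii)] $|\phi\rangle\langle\phi'|$ acting at one site, where each of $\phi,\phi'$ has the form $|p\rangle$ or $|p+1\rangle+t|p\rangle$ with $t\geq0$.
\end{itemize}
The variable $u$ is common to all factors, while the other parameters may vary. Then the trace of the product either vanishes identically in $u$ or has no zero in $\Hp$.
\end{proposition}

\begin{proof}
Suppose first that $s=\frac12$. The \emph{symbol} of an operator $M(u)$ on $n$ qubits, entire in $u$, is $\sum_{i,j\in\{0,1\}^n}M_{ij}(u)z^iw^j$. Call $M$ \emph{stable} if its symbol is identically zero, or has no zero with $u$ and all $z_k,w_k$ in $\Hp$. Tensor products preserve stability, and so do locally uniform limits, by Hurwitz' theorem.

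Contracting two indices replaces a symbol $A+Bz+Cw+Dzw$ by $A+D$. If the symbol is zero-free, put $z=w=(1-y)/(1+y)$ and multiply by $(1+y)^2$. This gives a polynomial $a_0+a_1y+a_2y^2$ without zeros in $|y|<1$. Hence $a_0\neq0$ and $|a_2|\leq|a_0|$, so that $a_0+ra_2\neq0$ for $0<r<1$. Since $a_0+a_2=2(A+D)$, Hurwitz' theorem shows that contractions preserve stability. So, therefore, do products and traces.

A positive diagonal matrix, $t+\sigma^+$ and $1+tu\sigma^1$ have the zero-free symbols
\[
t+t'zw,\qquad z\,(t/z+tw+1),\qquad (z+w)\big[(z+w)^{-1}+(z^{-1}+w^{-1})^{-1}+tu\big],
\]
and $t+\sigma^-$ and $1+t\sigma^1$ are treated likewise. Next, $1+\frac t2(1+\sum_i\sigma^i_1\sigma^i_2)$ has the symbol
\[
(1+z_1w_1)(1+z_2w_2)+t(1+z_1w_2)(1+z_2w_1).
\]
A zero would mean that $\chi(z_1)+t\chi(z_2)=0$, where $\chi(z)=(1+zw_1)/(1+zw_2)$. This is impossible for $t\geq0$, because $\chi(\Hp)$ is a disc or a point and does not contain $0$. Transposing the second qubit ($z_2\leftrightarrow w_2$) and conjugating it by $\sigma^1$ (inverting $z_2$ and $w_2$) both preserve stability. Thus
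\[
1+t\big(1+\sigma^1_1\sigma^1_2\pm\sigma^2_1\sigma^2_2\pm\sigma^3_1\sigma^3_2\big)
\]
is stable for all four choices of signs. Up to a constant, each pair term in $K$ is a non-negative combination of these four brackets. By the Lie-Trotter formula, the factors (i) are stable.

For general $s$, identify $\mathbb{C}^{2s+1}$ with the symmetric subspace of $2s$ qubits. The projection $\Pi$ onto it is stable, being the limit as $t\to\infty$ of $\exp(t\sum_{k<l}(T_{kl}-1))$, where $T_{kl}$ exchanges two qubits. The operator $\sigma^i$ is the restriction of the average of the Pauli matrices, so factors (i) are restrictions of qubit factors of the same type. Factors (ii) have the form $\Pi M\Pi$, with $M$ a factor (ii) on one qubit. Finally, for any $s$, the symbols of the vectors $|p\rangle$ and $|p+1\rangle+t|p\rangle$, $t>0$, are proportional to the elementary symmetric polynomials $e_p(z_1,\dots,z_{2s})$ and $e_{p+1}(z_1,\dots,z_{2s},t')$, with $t'>0$. These do not vanish for arguments in $\Hp$, by the Gauss-Lucas theorem applied to $y\mapsto\prod_k(y+z_k)$.
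\end{proof}

\section{Pinned partition functions}\label{pinned}

Fix $\beta_0>0$, a finite set $\Lambda$, an integer $N\geq3$ and a time step $\tau$ with $\min(\beta_0,1)/3\leq\tau\leq1$. Every $\beta\geq\beta_0$ can be written as $N\tau$. The letters $c,C,C_1,\dots$ denote positive constants depending only on $d,s,R,J,h,\beta_0$. In particular, they do not depend on the parameters $\kappa$ and $m$ introduced below, until these have been fixed. In this section, $\Phi$ need not be self-adjoint.

\subsection*{A space-time representation}

We use a Poisson-type expansion, in the spirit of \cite{AN}. Let $\eta=h/(4J(2R+1)^d)$. The four \emph{letters} are
\[
A^\pm=\eta+\sigma^\pm,\qquad B^\pm=\eta+(1\pm\sigma^3)/2 .
\]
A \emph{word} is a product of at most $(2s+1)^2$ letters, possibly empty. By irreducibility, words span all operators on $\mathbb{C}^{2s+1}$. A \emph{monomial} $W_\alpha$ on $X$ is a tensor product of words, one for each $x\in X$. Define
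\begin{align*}
K_{\{x,y\}}&=(J^1_{xy}+J^2_{xy})(A^+_xA^-_y+A^-_xA^+_y)+(J^1_{xy}-J^2_{xy})(A^+_xA^+_y+A^-_xA^-_y)\\
&\quad+2|J^3_{xy}|\,(B^+_xB^\pm_y+B^-_xB^\mp_y),\\
K_{\{x\}}&=\Big(h^1_x-\frac h2-2\eta\sum_{y\in\Lambda}J^1_{xy}\Big)(A^+_x+A^-_x)+2|h^3_x|\,B^\pm_x,
\end{align*}
where $\pm$ is the sign of $J^3_{xy}$ and of $h^3_x$, respectively. Put $K_X=0$ for $|X|\geq3$. Up to an additive constant, which we drop,
\begin{equation}\label{decomp}
-H^\Phi_\Lambda=u\sum_{x\in\Lambda}(\sigma^1_x-1)+\sum_{X\subset\Lambda}\big(K_X-\Phi(X)\big),\qquad u=h/2 .
\end{equation}
By \eqref{conds}, $K_X=\sum_\alpha c_\alpha W_\alpha$ with $0\leq c_\alpha\leq C$. We also fix expansions $-\Phi(X)=\sum_\alpha c'_\alpha W_\alpha$ with $|c'_\alpha|\leq C\norm\Phi$, and take $\varepsilon_0\leq1$ so small that $|c'_\alpha|\leq1$.

The \emph{cells} are the points $v=(x,j)$ of $\Lambda\times\mathbb{Z}_N$, where $j$ labels a time slice of length $\tau$. A \emph{vertical link} is a pair $\{(x,j),(x,j+1)\}$. A \emph{horizontal link} is a set $X\times\{j\}$, with $X\subset\Lambda$ non-empty and of diameter at most $R$. Two distinct links are adjacent if they share a cell. This graph has degree at most a constant $\Delta$. We denote its distance by $d(\cdot,\cdot)$ and the $r$-neighborhood of a set $E$ of links by $E^{(r)}$. Then
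\begin{equation}\label{growth}
|E^{(r)}|\leq C(1+r)^{d+1}|E| .
\end{equation}

A state of a vertical link $b$ is an index $p\in\{0,\dots,2s\}$, and we set $n_b=0$. A state of a horizontal link $b=X\times\{j\}$ is a sequence of $n_b\geq0$ points $(t_i,\alpha_i)$, where $0<t_1<t_2<\dots<\tau$ and $\alpha_i$ labels a monomial on $X$. On these sequences, let $\pi_b$ be the measure $\prod_ic_{\alpha_i}dt_i$, the empty sequence having mass $1$. Define $\pi^\Phi_b$ and $\bar\pi_b$ in the same way, with $c_\alpha+c'_\alpha$ and $c_\alpha+1$ in place of $c_\alpha$. On vertical links, all three are counting measure. The product measures over a set $T$ of links satisfy
\begin{equation}\label{dominate}
\pi_T\leq\bar\pi_T,\qquad|\pi^\Phi_T|\leq\bar\pi_T,\qquad|\pi^\Phi_T-\pi_T|\leq C\norm\Phi\,\bar\pi_T,
\end{equation}
since $\prod_i(c_i+t)-\prod_ic_i\leq t\prod_i(c_i+1)$ for $0\leq t\leq1$.

A \emph{configuration} $\omega$ assigns a state to every link. The links containing a cell $v=(x,j)$ then provide an initial index $p$, a final index $p'$, and $k=\sum_{b\ni v}n_b$ words $L_1,\dots,L_k$ acting at $x$ at times $t_1\leq\dots\leq t_k$. (Ties are broken by a fixed ordering of the links.) Set
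\[
w_v(\omega)=\langle p'|\,e^{(\tau-t_k)u(\sigma^1-1)}L_k\cdots L_1\,e^{t_1u(\sigma^1-1)}\,|p\rangle,\qquad w(\omega)=\prod_vw_v(\omega).
\]
All factors have non-negative entries. Each letter has norm at most $2$ and dominates $\eta\cdot1$ entrywise, and all entries of $e^{\tau u(\sigma^1-1)}$ exceed $c$. Hence
\begin{equation}\label{wbounds}
e^{-C(1+k)}\leq w_v\leq e^{Ck}.
\end{equation}

A \emph{pinning} $a$ assigns states to a set $D(a)$ of links. We write $n(a)=\sum_{b\in D(a)}n_b$ and $|a|=|D(a)|+n(a)$, and denote the union of pinnings with disjoint domains by juxtaposition. Let
\[
Z^\Phi(a)=\int\pi^\Phi_{D(a)^c}(d\omega)\,w(a\omega),\qquad Z(a)=Z^0(a)>0 .
\]
For $\Phi=0$, the normalized integrand is a probability measure on the configurations extending $a$; we denote its expectation by $\EE_a$. Summing the Dyson series on the unpinned links gives
\begin{equation}\label{trace}
Z^\Phi(a)=\tr U(a).
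\end{equation}
Here $U(a)$ is the time-ordered product over $[0,N\tau]$ whose generator in slice $j$ is
\begin{equation}\label{generator}
-H^\Phi_\Lambda-\sum_{X:\,X\times\{j\}\in D(a)}\big(K_X-\Phi(X)\big),
\end{equation}
with $W_\alpha$ inserted at each point of a pinned horizontal link, and $|p\rangle\langle p|$ at each pinned vertical link. In particular, $Z^\Phi(\emptyset)=\tr e^{-N\tau H^\Phi_\Lambda}$.

\subsection*{The main estimate}

Let $E_0$ be a set of links. A measurable complex function $F$ of the pinnings with $D(a)\subset E_0$ is \emph{admissible on $E_0$} if:
\begin{itemize}
\item[(F1)] $F(a)=\int\pi^\Phi_b(d\omega)\,F(a\omega)$ for every $b\in E_0\setminus D(a)$;
\item[(F2)] whenever $D(a)$ contains a link $b$ and all links adjacent to it, $F(a)/\prod_{v\in b}w_v(a)$ does not depend on the state of $b$;
\item[(F3)] $|F(a)|\leq e^{C_0|a|}$.
\end{itemize}
The constant $C_0$ is the one supplied in Section \ref{apps}; it does not depend on $\varepsilon_0\leq1$. We compare $F$ with the unperturbed model through
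\[
Q(a)=F(a)\,Z(\emptyset)/Z(a).
\]
Since $Z$ satisfies (F2) too, $Q(a)$ does not depend on the state of a link all of whose neighbors are pinned.

Given an integer $m\geq2$, call a link \emph{heavy} if $n_b>m$, and a pinning \emph{light} if it has no heavy link. Let $n^*(a)$ be the sum of $n_b$ over the heavy links of $a$. For $\kappa,\lambda>0$ and $E\subset E_0$, set
\[
\norm F_{E,\lambda}=\sup_{a:\,D(a)\subset E}|Q(a)|\,e^{-\lambda|D(a)|-\kappa n^*(a)} .
\]

\begin{proposition}\label{PL}
There are constants $\kappa,m,\lambda,\varepsilon_0>0$ such that the following holds whenever $\norm\Phi\leq\varepsilon_0$ and $F$ is admissible on $E_0$.
\begin{itemize}
\item[(i)] If $F(\emptyset)=0$, $E\neq\emptyset$ and $E^{(r)}\subset E_0$, then $\norm F_{E,\lambda}\leq e^{C|E|-cr}$.
\item[(ii)] If $E_0$ is the set of all links, then $\norm F_{E_0,\lambda}=|F(\emptyset)|$.
\end{itemize}
\end{proposition}

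The proof rests on three lemmas. The first one controls the number of points on a link. Put $\theta=1/(2\Delta)$, so that $\sum_g\theta^{d(f,g)}\leq2$ for every link $f$, and let
\[
\rho_f(a)=\sum_{g\in D(a)}\theta^{d(f,g)}n_g .
\]

\begin{lemma}\label{moments}
For every pinning $a$, every set $T$ of links disjoint from $D(a)$, and every $k\geq0$,
\begin{equation}\label{mom}
\int\bar\pi_T(d\omega)\,e^{kn(\omega)}\,\frac{Z(a\omega)}{Z(a)}\leq\exp\Big(Ce^k|T|+C\sum_{f\in T}\rho_f(a)\Big).
\end{equation}
Moreover, $Z(a)\geq e^{-C|a|}Z(\emptyset)$.
\end{lemma}

\begin{proof}
By \eqref{wbounds}, configurations $\omega,\omega'$ that agree outside a set $T$ satisfy
\begin{equation}\label{compare}
w(\omega)\leq w(\omega')\exp\Big(C_1\Big[|T|+\sum_{f\in T}n_f(\omega)+\sum_{f\in T^{(1)}}n_f(\omega')\Big]\Big).
\end{equation}
Take $T=\{b\}$, with $b$ horizontal and unpinned, and let $b$ be empty in $\omega'$. Conditionally on all other links, the expectation of $e^{t_0n_b}$ is then at most $\exp(C_2e^{t_0}+C_2\sum_{f\sim b}n_f)$, for any $t_0>0$. By Jensen's inequality,
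\begin{equation}\label{onelink}
\EE_a\big[e^{tn_b}\,\big|\,\text{other links}\big]\leq\exp\Big(\frac{C_2t}{t_0}\Big[e^{t_0}+\sum_{f\sim b}n_f\Big]\Big),\qquad0\leq t\leq t_0 .
\end{equation}
For vertical links this is trivial.

Let $q=\Delta+1$, and fix $t_0\geq qC_1$ with $qC_2\Delta/t_0\leq\theta/2$. Let $\mathsf M$ be $qC_2/t_0$ times the adjacency matrix. Its $\ell^1$ and $\ell^\infty$ operator norms are at most $\theta/2$, so $\sum_{j\geq0}\mathsf M^j(f,g)\leq2\theta^{d(f,g)}$. The function $\psi(y)=\log\EE_a\exp(\sum_fy_fn_f)$ is finite, continuous and increasing. Color the links with $q$ colors, adjacent links being colored differently. Links of one color are conditionally independent given the others. For $0\leq y_f\leq t_0/q$, we take out the pinned links, apply H\"older's inequality over the colors, and use \eqref{onelink}. This gives
\[
\psi(y)\leq\sum_{g\in D(a)}y_gn_g+C\sum_fy_f+\psi(\mathsf My).
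\]
Since $\psi(\mathsf M^jy)\to0$, iteration yields $\psi(y)\leq C\sum_fy_f(1+\rho_f(a))$. As $\rho_f\leq\rho_g/\theta$ for adjacent $f,g$, it follows that
\begin{equation}\label{fixedexp}
\EE_a\exp\Big(C_1\sum_{f\in T^{(1)}}n_f\Big)\leq\exp\Big(C|T|+C\sum_{f\in T}\rho_f(a)\Big).
\end{equation}

Now integrate \eqref{compare} over the states of $\omega$ on $T$, against $e^{kn}\bar\pi_T$, and over the configurations $\omega'$ extending $a$, against $\pi_{D(a)^c}$. Since $\pi_T$ has mass at least $1$ and $\int e^{(k+C_1)n_b}d\bar\pi_b\leq\exp(Ce^k)$, we obtain \eqref{mom} from \eqref{fixedexp}.

For the last claim, apply \eqref{compare} with $T=D(a)$ and with $\omega'$ equal to $a$ on $T$. The mass of $\pi_T$ is at most $e^{C|T|}$, so integration over $\omega$ gives
\[
Z(a)\geq e^{-C|a|}\,Z(\emptyset)\,\EE_\emptyset\exp\Big(-C_1\sum_{f\in T^{(1)}}n_f\Big).
\]
We conclude by using $\EE e^{-Y}\geq1/\EE e^{Y}$ and \eqref{fixedexp} for the empty pinning.
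\end{proof}

The second lemma is where the Lee-Yang theorem enters. Its proof follows the pattern of \cite{PL,FR1,FR2}. Zero-freeness under pinning is used for a related purpose, in classical systems, in \cite{CLV}.

\begin{lemma}\label{mixing}
There is a constant $C_*$ such that the following holds for all large $m$, with $\ell=\lceil e^{C_*m}\rceil$. Let $b$ be a link, $S$ a set of links at distance at least $\ell$ from $b$, and $a$ a light pinning of links outside $S\cup\{b\}$. Then, for all light pinnings $\zeta,\zeta'$ of $b$ and $\xi,\xi'$ of $S$,
\begin{equation}\label{cross}
\Big|\log\frac{Z(a\zeta\xi)\,Z(a\zeta'\xi')}{Z(a\zeta'\xi)\,Z(a\zeta\xi')}\Big|\leq e^{-\sqrt\ell}.
\end{equation}
\end{lemma}

\begin{proof}
We let $u$ vary in \eqref{decomp}, keeping the $K_X$ fixed, and denote the logarithm in \eqref{cross} by $\Xi(u)$.

\emph{Complex fields.} One passes from $\zeta$ to $\zeta'$ in at most $Cm$ steps, each of which inserts or deletes one letter, or shifts one index in $|p\rangle\langle p'|$ by one. By \eqref{trace}, all intermediate partition functions are traces as in Proposition \ref{LYprop}. They are positive for $u>0$, hence zero-free in $\Hp$. Let $\chi(u)$ be the ratio of two consecutive ones, with the additional letter or the larger index in the numerator. By linearity, $\chi+t$ is again a ratio of such traces for every $t\geq0$. Thus $\chi$ omits $(-\infty,0]$. Adding up principal logarithms, we find that $\Xi$ extends analytically to $\Hp$, with
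\begin{equation}\label{ImXi}
|\operatorname{Im}\Xi(u)|<C_3m .
\end{equation}

\emph{Large real fields.} Consider one of the four pinnings in \eqref{cross}. Let $|+\rangle$ be the unit eigenvector of $\sigma^1$ with eigenvalue $1$ and positive entries, and let $P$ be the projection onto it. Then $\norm{e^{tu(\sigma^1-1)}-P}=e^{-tu/s}$.

In each cell $v$, choose a time $t_v$ at distance at least $c/m$ from the ends of the slice and from the pinned points acting in $v$, by a rule depending only on these points. Insert $1=P+(1-P)$ at $t_v$. The times $t_v$ cut the time axes of the sites into \emph{segments}, one for each vertical link. On each unpinned horizontal link, write $K_X=k_X+K'_X$, where $k_X$ is the expectation of $K_X$ in $|+\rangle^{\otimes X}$, and expand in a Dyson series in $K'_X$. The scalars $k_X$ cancel in \eqref{cross}.

In a term of this expansion, call a cell \emph{excited} if it carries $1-P$, and a link \emph{excited} if it carries at least one $K'_X$. An excited cell or link (an \emph{object}) occupies all segments that meet its cells. A \emph{polymer} $\Gamma$ is a set of objects that is connected through commonly occupied segments. An unoccupied segment $I$ has $P$ at both ends. It contributes a matrix element $z_I=\langle+|\cdots|+\rangle$, and $z_I\geq e^{-Cm}$ for all $u>0$ because each letter dominates $\eta\cdot1$. Since $P$ has rank one, the partition function equals, up to the scalar factors,
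\begin{equation}\label{polymer}
\prod_Iz_I\cdot\sum_{\{\Gamma_i\}}\prod_iz(\Gamma_i).
\end{equation}
The sum runs over families of polymers occupying disjoint sets of segments, and $z(\Gamma)$ is the amplitude of the segments occupied by $\Gamma$, divided by their $z_I$.

To bound $z(\Gamma)$, fix the times of the $K'$-insertions. Filling the remaining segments with $P$, we can write the amplitude as the trace of a time-ordered product on at most $C|\Gamma|$ sites. Estimating by operator norms gives $e^{Cm|\Gamma|}$, times a factor $C_4\geq\max_X\norm{K'_X}$ for each insertion.

We improve on this as follows. Let $\delta=u^{-1/2}$, with $u$ so large that $\delta<c/m$. Select at least $c|\Gamma|$ objects of $\Gamma$ such that no link meets two of them. A selected cell $v$ is \emph{good} if no $K'$ acts in $v$ within time $\delta$ of $t_v$. A selected link is \emph{good} if its first insertion is farther than $\delta$ from the ends of the slice and from all other insertions, pinned or not, acting in its cells. Each good object improves the bound by a factor $2e^{-\delta u/s}$. For a cell, this is because $1-P$ is followed by free evolution for a time $\delta$. For a link, it is because $K'_X$ stands between two such evolutions of the sites of $X$, and $P^{\otimes X}K'_XP^{\otimes X}=0$. (The projections at the times $t_v$ commute with the free evolution, so they do not interfere.)

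Up to a factor $e^{C|\Gamma|}$, integration over the insertions is an expectation over independent Poisson processes of rate $C_4$ on the links of $\Gamma$. The events that the selected objects fail to be good (for a link: that it has an insertion and is not good) are independent, each of probability at most $Cm\delta$. Therefore
\[
|z(\Gamma)|\leq e^{Cm|\Gamma|}\big(Cm\,u^{-1/2}+2e^{-\sqrt u/s}\big)^{c|\Gamma|},
\]
as soon as the bracket is less than $1$.

For $u\geq u_1:=e^{C_5m}$, with $C_5$ large, we thus have $|z(\Gamma)|\leq e^{-C'|\Gamma|}$ with $C'$ as large as we wish. Polymers are connected sets in a graph of bounded degree, so the Koteck\'y-Preiss theorem \cite{KP} applies. It states that the logarithm of the sum in \eqref{polymer} is an absolutely convergent sum over clusters of polymers, in which the clusters of total size at least $k$ that occupy a given segment contribute at most $Ce^{-k}$ in absolute value. Each $z_I$ and each cluster depends only on the pins in the cells met by its segments. Hence all terms cancel in $\Xi$, except for clusters that reach both $b$ and $S$. This proves that
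\begin{equation}\label{large}
|\Xi(u)|\leq Ce^{-c\ell},\qquad u\geq u_1 .
\end{equation}

\emph{Interpolation.} By \eqref{ImXi}, $\Psi=\tanh(\pi\Xi/(4C_3m))$ is analytic and bounded by $1$ in $\Hp$. The map $y\mapsto u_1\sin y$ sends the strip $0<\operatorname{Re}y<\pi/2$ into $\Hp$, and its right edge onto $[u_1,\infty)$. The three-lines theorem and \eqref{large} give
\[
|\Psi(h/2)|\leq(Ce^{-c\ell})^{h/(\pi u_1)}.
\]
With $C_*=3C_5$, we obtain $|\Xi(h/2)|\leq Cm\exp(-c\ell^{2/3})\leq e^{-\sqrt\ell}$ for large $m$.
\end{proof}

From now on, $\ell$ is as in Lemma \ref{mixing}. We let $\nu=\lceil C(1+\ell)^{d+1}\rceil$ be the bound \eqref{growth} on the size of a ball of radius $\ell$, and set
\[
\lambda=1/\nu .
\]
Note that $\nu\leq e^{Cm}$. Let $\rho^*_f(a)$ be the part of $\rho_f(a)$ due to heavy links. We call $b\in D(a)$ \emph{removable} if $\rho^*_f(a)\leq m$ for all $f$ within distance $\ell$ of $b$.

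The third lemma removes such a pin, at the price of a small term in which a whole ball is pinned. A similar step, for probability measures, underlies the sampling algorithm of Anand and Jerrum \cite{AJ}.

\begin{lemma}\label{remove}
Given $\kappa$, the following holds if $m$ is large and $\varepsilon_0$ is small, depending on $m$. Let $F$ be admissible on $E_0$, let $b\in D(a)$ be removable, and suppose that $B=\{b\}^{(\ell)}\subset E_0$. Let $a'$ be $a$ with $b$ unpinned. Then
\[
|Q(a)-Q(a')|\leq\frac\lambda{12}\,M,\qquad M:=\sup_\omega|Q(a'\omega)|\,e^{-\kappa n^*(\omega)},
\]
where $\omega$ ranges over the pinnings with domain $B\setminus D(a')$.
\end{lemma}

\begin{proof}
Since $b$ is removable, $a$ has no heavy link in $B$, and $\rho_f(a')\leq\rho_f(a)\leq3m$ for $f\in B$. Let $S$ be the set of unpinned links at distance exactly $\ell$ from $b$. By (F2), $Q(a'\omega)$ depends only on the restriction $\xi$ of $\omega$ to $S$; call it $\tilde Q(\xi)$. Choosing $\omega$ light outside $S$, we see that $|\tilde Q(\xi)|\leq Me^{\kappa n^*(\xi)}$. For $\tilde a\in\{a,a'\}$, (F1) gives
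\[
Q(\tilde a)=\int\pi^\Phi_{B\setminus D(\tilde a)}(d\omega)\,\frac{Z(\tilde a\omega)}{Z(\tilde a)}\,\tilde Q(\xi).
\]
By \eqref{dominate} and \eqref{mom},
\begin{equation}\label{err1}
|Q(\tilde a)-\EE_{\tilde a}\tilde Q|\leq C\varepsilon_0\,e^{C(e^\kappa+m)\nu}M .
\end{equation}

Let $\mathcal L$ be the event that no link of $S\cup\{b\}$ is heavy. If $T$ is the set of heavy links in $S\cup\{b\}$ and $\log m\geq\kappa$, then
\[
e^{\kappa n^*(\xi)}\leq e^{-(\log m-\kappa)m|T|}\,m^{\sum_{f\in T}n_f}.
\]
We sum over $T\neq\emptyset$ and use \eqref{mom} with $k=\log m$. This yields
\[
\EE_{\tilde a}\big[e^{\kappa n^*(\xi)};\mathcal L^c\big]\leq\epsilon_m:=\big(1+e^{-m\log m+(\kappa+C)m}\big)^\nu-1,
\]
and consequently
\begin{equation}\label{err2}
\big|\EE_{\tilde a}\tilde Q-\EE_{\tilde a}[\tilde Q\,|\,\mathcal L]\big|\leq2\epsilon_mM .
\end{equation}

Given $\mathcal L$ and the state $\zeta$ of $b$, the law of $\xi$ is proportional to $Z(a'\zeta\xi)\,\pi_S(d\xi)$ on light pinnings. In $a'\zeta\xi$, every link at distance $\ell$ from $b$ is pinned, so the partition function is the product of an inner and an outer factor. Hence $Z(a'\zeta\xi)/Z(a'\zeta'\xi)$ does not change if the pins outside $B$ are dropped. The remaining pins are light, and Lemma \ref{mixing} applies. It shows that the laws of $\xi$ for two light states $\zeta,\zeta'$ have a relative density whose logarithm is at most $e^{-\sqrt\ell}$ in absolute value. Averaging over $\zeta'$, we get
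\begin{equation}\label{err3}
\big|\EE_a[\tilde Q\,|\,\mathcal L]-\EE_{a'}[\tilde Q\,|\,\mathcal L]\big|\leq2e^{-\sqrt\ell}M .
\end{equation}
Both $\nu\epsilon_m$ and $\nu e^{-\sqrt\ell}$ tend to $0$ as $m\to\infty$. The claim follows from \eqref{err1}--\eqref{err3}, upon choosing first $m$ and then $\varepsilon_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PL}]
By (F3) and Lemma \ref{moments}, $|Q(a)|\leq e^{C_6|a|}$ for some $C_6\geq1$. We will take $\kappa\geq C_6$. Since $|a|\leq(m+1)|D(a)|+n^*(a)$, we then have, for every $E\subset E_0$,
\begin{equation}\label{apriori}
\norm F_{E,\lambda_1}\leq1,\qquad\norm F_{E,\lambda}\leq e^{\lambda_1|E|},\qquad\text{where }\lambda_1=C_6(m+1).
\end{equation}
Let $E$ be such that $E^{(\ell+1)}\subset E_0$, and put $\mathcal M=\norm F_{E^{(\ell+1)},\lambda}$.

\emph{Heavy links.} Suppose that $D(a)\subset E^{(\ell)}$. Let $T$ be the set of unpinned links adjacent to a heavy link of $a$, and let $a^\circ$ be obtained from $a$ by emptying its heavy links. By (F2), $Q(a\omega)=Q(a^\circ\omega)$ for every pinning $\omega$ of $T$. By (F1) and \eqref{mom},
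\begin{align*}
|Q(a)|&\leq\int\bar\pi_T(d\omega)\,\frac{Z(a\omega)}{Z(a)}\,|Q(a^\circ\omega)|\\
&\leq\mathcal M\exp\Big(\lambda|D(a)|+\lambda|T|+Ce^\kappa|T|+C\sum_{f\in T}\rho_f(a)\Big).
\end{align*}
Here $|T|\leq\Delta n^*(a)/m$ and $\sum_{f\in T}\rho_f(a)\leq2m|T|+2n^*(a)$. If $m\geq e^\kappa$, the last three terms in the exponent therefore add up to at most $C_7n^*(a)$, with $C_7$ independent of $\kappa$ and $m$. We now fix $\kappa=\max(C_6,C_7+1)$, and then $m\geq e^\kappa$ and $\varepsilon_0$ according to Lemma \ref{remove}. Thus
\begin{equation}\label{heavy}
|Q(a)|\leq\mathcal M\,e^{\lambda|D(a)|+(\kappa-1)n^*(a)} .
\end{equation}

\emph{Removing pins.} We claim that, for all $a$ with $D(a)\subset E^{(\ell)}$ and all $G\subset D(a)\cap E$,
\begin{equation}\label{induct}
|Q(a)|\leq\mathcal M\exp\big(\lambda|D(a)|-\tfrac34\lambda|G|+\kappa n^*(a)\big).
\end{equation}
We use induction on $|G|$. Since $\sum_f\rho^*_f(a)\leq2n^*(a)$, at most $2\nu n^*(a)/m$ pinned links are not removable. If $G$ contains no removable link, in particular if $G=\emptyset$, then $\lambda|G|\leq n^*(a)$, and \eqref{induct} follows from \eqref{heavy}.

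Otherwise, apply Lemma \ref{remove} to a removable $b\in G$. Let $\mathcal M'$ be the right side of \eqref{induct} for $a'$ and $G\setminus\{b\}$. The induction hypothesis, applied to $a'$ and to the pinnings $a'\omega$, gives $|Q(a')|\leq\mathcal M'$ and $M\leq e^{\lambda\nu}\mathcal M'\leq3\mathcal M'$. Hence $|Q(a)|\leq e^{\lambda/4}\mathcal M'$, which is \eqref{induct}.

Taking $G=D(a)$, we arrive at
\begin{equation}\label{gain}
|Q(a)|\leq\norm F_{E^{(\ell+1)},\lambda}\;e^{\lambda|D(a)|/4+\kappa n^*(a)}\qquad\text{if }D(a)\subset E .
\end{equation}
If $E=E_0$ is the set of all links, this implies that $\norm F_{E_0,\lambda}\leq\max\big(|F(\emptyset)|,e^{-3\lambda/4}\norm F_{E_0,\lambda}\big)$. The norm is finite and at least $|F(\emptyset)|$, so (ii) follows.

\emph{Iteration.} Suppose that $F(\emptyset)=0$. Only pinnings with $|D(a)|\geq1$ then contribute to the norms, and \eqref{gain} yields
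\begin{equation}\label{contract}
\norm F_{E,\lambda}\leq\norm F_{E,\lambda/2}\leq e^{-\lambda/4}\norm F_{E^{(\ell+1)},\lambda}.
\end{equation}
This contraction alone is too slow to overcome the bound $e^{\lambda_1|E|}$ in \eqref{apriori}. However, let $\vartheta\in(0,1)$ be defined by $\lambda=(1-\vartheta)\lambda/2+\vartheta\lambda_1$. By the definition of the norms, \eqref{apriori} and \eqref{contract},
\begin{equation}\label{threecircles}
\norm F_{E,\lambda}\leq\norm F_{E,\lambda/2}^{1-\vartheta}\,\norm F_{E,\lambda_1}^{\vartheta}\leq\norm F_{E^{(\ell+1)},\lambda}^{1-\vartheta}.
\end{equation}
Let $E$ and $r$ be as in (i), and let $k=\lfloor r/(2\ell+2)\rfloor$. We apply \eqref{contract} $k$ times and then \eqref{threecircles} $k$ times, to successive neighborhoods of $E$. With \eqref{apriori}, this gives
\[
\log\norm F_{E,\lambda}\leq-k\lambda/4+(1-\vartheta)^k\lambda_1|E^{(r)}| .
\]
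By \eqref{growth}, the last term is at most $C|E|$, uniformly in $r$. This proves (i).
\end{proof}

\section{Applications}\label{apps}

We first explain how equilibrium states give rise to admissible functions. Let $\Phi$ be self-adjoint, let $\Lambda_0\subset\Lambda$, and let $\mathcal K$ be a Hilbert space. On $\cH_\Lambda\otimes\mathcal K$, consider $H=H^\Phi_\Lambda+V$, where $V$ is self-adjoint, bounded below, and acts trivially on the factor $\cH_{\Lambda_0}$. Define $U(a)$ as before, with $H$ in place of $H^\Phi_\Lambda$ in \eqref{generator}. We use two kinds of functions:
\begin{align}
F(a)&=\tr\big(O'U(a)\big)\big/\tr e^{-N\tau H}, &&\mathcal K=\mathbb C,\quad O'\in\cA_{\Lambda\setminus\Lambda_0},\quad\norm{O'}\leq1;\label{FT}\\
F(a)&=\langle\Omega',U(a)\Omega\rangle, &&H\geq0,\quad\norm\Omega=\norm{\Omega'}=1.\label{FV}
\end{align}
Let $E_0$ consist of the links contained in $\Lambda_0\times\mathbb{Z}_N$. In case \eqref{FV}, we omit the vertical links between the last slice and the first.

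Both functions are admissible on $E_0$. Property (F1) is the Dyson expansion in $K_X-\Phi(X)$, or the identity $\sum_p|p\rangle\langle p|=1$. For (F2), suppose that all links containing a cell $v=(x,j)$ are pinned. Then $x$ is decoupled from the rest of the system during slice $j$, and its evolution there is $w_v\,|p'\rangle\langle p|$. So the state of $b$ enters only through the scalars $w_v$, $v\in b$. (For a vertical link, the remaining factor $\langle p|p\rangle$ equals $1$.) For (F3), expand in the subtracted terms in \eqref{generator}. This writes $U(a)$ as a sum of integrals of products
\[
e^{-t_0H}M_1e^{-t_1H}\cdots M_ke^{-t_kH},\qquad\sum_it_i=N\tau,
\]
for which $\prod_i\norm{M_i}$ has total integral at most $e^{C_0|a|}$. Each product contributes at most $\prod_i\norm{M_i}$, by H\"older's inequality for traces in case \eqref{FT}, and because $H\geq0$ in case \eqref{FV}. Note that $C_0$ does not depend on $V$.

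Linear combinations of such functions, with coefficients of total modulus at most $1$, are again admissible.

For $O\in\cA_X$, let $F_O$ be the quantity obtained from $F(\emptyset)$ by inserting $O$ at the beginning of a slice $j$. Let $E$ be the set of links meeting $X\times\{j\}$, and assume that $E\subset E_0$. Expand $F_O$ over the pinnings $a$ of $E$, as in (F1). The presence of $O$ replaces the factor $\prod_{v\in X\times\{j\}}w_v(a)$ in $F(a)$ by a matrix element of modulus at most $\norm Oe^{Cn(a)}$. By \eqref{wbounds} and \eqref{mom},
\begin{equation}\label{obs}
|F_O|\leq\norm O\int\bar\pi_E(da)\,e^{C|a|}\,|F(a)|\leq\norm O\,e^{C|X|}\,\norm F_{E,\lambda}.
\end{equation}
Proposition \ref{PL}(i) thus yields
\begin{equation}\label{master}
|F_O|\leq\norm O\,e^{C|X|-cr}\qquad\text{if }F(\emptyset)=0\text{ and }E^{(r)}\subset E_0 .
\end{equation}

\subsection*{Boundary conditions and clustering}

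Let $\beta=N\tau$ and $\Lambda_0=\Lambda\setminus Y$. Let $F$ be half the difference of the functions \eqref{FT} for $H^\Phi_\Lambda+V$ and for $H^\Phi_\Lambda$, with $O'=1$. Then $F(\emptyset)=0$, and $E^{(r)}\subset E_0$ as long as $R(r+1)<\dist(X,Y)$. Thus \eqref{master} proves Theorem \ref{quant}(a), which is trivial if $\dist(X,Y)\leq R$.

Similarly, take $V=0$ and $j=1$, and subtract from \eqref{FT} the function for $O'=1$, multiplied by $\langle O'\rangle$. For $O'\in\cA_Y$ and $\langle\,\cdot\,\rangle=\langle\,\cdot\,\rangle_{\beta,H^\Phi_\Lambda}$, we find that
\[
|\langle OO'\rangle-\langle O\rangle\langle O'\rangle|\leq\norm O\norm{O'}\,e^{C|X|-c\dist(X,Y)} .
\]
The correlation length is therefore bounded uniformly in $\beta\geq\beta_0$.

\subsection*{The gap and the ground state}

Suppose that $H\geq0$ and $H\Omega=0$. In \eqref{FV}, take $\Omega'\perp\Omega$, $\tau=1$, $N=2n$ and $j=n+1$. Then $F(\emptyset)=0$, and \eqref{master} applies with $r=n-2$, provided that $\dist(X,\Lambda\setminus\Lambda_0)>Rn$. Denoting the constant $c$ in \eqref{master} by $\gamma$, we obtain
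\begin{equation}\label{timedecay}
|\langle\Omega',e^{-nH}O\Omega\rangle|\leq\norm O\,e^{C|X|-\gamma n}.
\end{equation}
If this holds for all large $n$, the component of $O\Omega$ orthogonal to $\Omega$ has its spectral measure in $[\gamma,\infty)$. If, moreover, the vectors $O\Omega$ are dense, then $H\geq\gamma$ on $\Omega^\perp$.

For Theorem \ref{main}(a), take $\Lambda_0=\Lambda$ and $\mathcal K=\mathbb C$. Let $-V$ be the lowest eigenvalue of $H^\Phi_\Lambda$, and $\Omega$ any corresponding unit eigenvector. Then \eqref{timedecay} holds for all $n\geq2$, and every vector has the form $O\Omega$. This proves (a).

Next, consider a ground state of the infinite system; ground states and KMS states exist by compactness \cite[Section 6.2]{BR}. In the GNS representation, the dynamics is generated by an operator $H\geq0$ that annihilates the cyclic vector $\Omega$. For any finite $\Lambda$, the representation space factorizes as $\cH_\Lambda\otimes\mathcal K$. Let $\Lambda_0$ be the set of sites farther than $R$ from $\mathbb{Z}^d\setminus\Lambda$. Every $A\in\cA_{\Lambda_0}$ preserves the domain of $H$ and satisfies $[H,A]=[H^\Phi_\Lambda,A]$. Hence $V=H-H^\Phi_\Lambda$ commutes with $\cA_{\Lambda_0}$ and is of the kind allowed above. Since $\Lambda$ is arbitrary, \eqref{timedecay} holds for all $n\geq2$ and all local $O$. This gives the gap.

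Given two ground states, let $F$ be half the difference of their functions \eqref{FV}, with $\Omega'=\Omega$. Then $F(\emptyset)=0$, and $2F_O$ is the difference of the two expectations of $O$. Letting $\Lambda\nearrow\mathbb{Z}^d$ and $n\to\infty$ in \eqref{master}, we see that it vanishes. This completes the proof of Theorem \ref{main}(b).

\subsection*{KMS states}

Let $\varphi_0$ be a KMS state at $\beta\geq\beta_0$, and fix a finite set $\Lambda_0$. Let $W$ be the sum of the interaction terms that meet both $\Lambda_0$ and its complement. We use the following standard facts. By the Gibbs condition \cite[Section 6.2.2]{BR}, removing $W$ from $\varphi_0$ by Araki's perturbation theory gives a faithful state $\psi$, which is the product of the Gibbs state of $H^\Phi_{\Lambda_0}$ and a state of the complement. By the variational characterization of perturbed states \cite[Chapter 12]{OP}, $\varphi_0$ is the only minimizer of
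\[
\mathcal F(\varphi)=S(\varphi\|\psi)+\beta\varphi(W).
\]
Finally, the relative entropy $S(\varphi\|\psi)$ is the increasing limit of the relative entropies of the restrictions to $\cA_\Lambda$, as $\Lambda\nearrow\mathbb{Z}^d$ \cite[Chapter 5]{OP}.

For $\Lambda$ containing $\Lambda_0$ and the support of $W$, let $\mathcal F_\Lambda$ be the corresponding functional on states of $\cA_\Lambda$. Its minimizer $\varphi_\Lambda$ has a density matrix proportional to $\exp(\log\psi_\Lambda-\beta W)$, where $\psi_\Lambda$ is the density matrix of $\psi$ on $\cA_\Lambda$. By the product form of $\psi$, $\varphi_\Lambda$ is the Gibbs state of $H^\Phi_\Lambda+V_\Lambda$, for some self-adjoint $V_\Lambda\in\cA_{\Lambda\setminus\Lambda_0}$. For two such sets $\Lambda'\subset\Lambda$,
\[
\mathcal F_{\Lambda'}(\varphi_\Lambda)\leq\mathcal F_\Lambda(\varphi_\Lambda)\leq\mathcal F_\Lambda(\varphi_0)\leq\mathcal F(\varphi_0).
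\]
Every limit point of the $\varphi_\Lambda$ therefore minimizes $\mathcal F$, so $\varphi_\Lambda\to\varphi_0$. For $O\in\cA_X$ with $X\subset\Lambda_0$, Theorem \ref{quant}(a) now gives
\[
\limsup_{\Lambda\nearrow\mathbb{Z}^d}\big|\varphi_0(O)-\langle O\rangle_{\beta,H^\Phi_\Lambda}\big|\leq\norm O\,e^{C|X|-c\dist(X,\mathbb{Z}^d\setminus\Lambda_0)} .
\]
As $\Lambda_0$ is arbitrary, $\varphi_0$ is the limit of the Gibbs states with free boundary conditions. In particular, it is unique.

By \cite[Proposition 6.2.45]{BR}, there is a $\beta_0>0$, depending only on $d,s,R,J$, such that the KMS state is also unique for $\beta\leq\beta_0$ and $\norm\Phi\leq1$. This choice of $\beta_0$ completes the proof of Theorem \ref{main}.

\subsection*{Analyticity in the perturbation}

Finally, let $\Phi$ be arbitrary, with $\norm\Phi\leq\varepsilon_0$. The function $Z^\Phi$ satisfies (F1) and (F2) on the set of all links. By \eqref{wbounds}, a small positive multiple $F$ of it satisfies (F3), provided $C_0$ was chosen large enough; only the multiple depends on $\Lambda$ and $N$. This function is not identically zero, since it is positive when all links are pinned. By Proposition \ref{PL}(ii), $|F(\emptyset)|=\norm F_{E_0,\lambda}>0$, that is, $\tr e^{-\beta H^\Phi_\Lambda}\neq0$. Moreover, \eqref{obs} gives $|F_O|\leq\norm Oe^{C|X|}|F(\emptyset)|$. This proves Theorem \ref{quant}(b).

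In particular, for self-adjoint $\Phi$, the functions $z\mapsto\langle O\rangle_{\beta,H^{z\Phi}_\Lambda}$ are analytic in the unit disc and bounded uniformly in $\Lambda$ and $\beta\geq\beta_0$. For real $z$, they converge as $\Lambda\nearrow\mathbb{Z}^d$. The limits converge in turn as $\beta\to\infty$, because limit points of KMS states are then ground states. As in \cite{FR1}, Vitali's theorem extends both limits to the whole disc. Thus all local expectations in the KMS states with $\beta\geq\beta_0$, and in the ground state, are analytic in the strength $z$ of the perturbation for $|z|<1$.

\end{document}
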